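# Counting graphs with an arbitrary degree sequence in deterministic quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm which, for every degree sequence $D=(d_1,\dots,d_n)$, approximates the number of labeled graphs with degrees $D$ within relative error $\epsilon$ in time $\exp\{\ln^{O(1)}(n/\epsilon)\}$. No tameness, density or stability is assumed. The same bound holds for 0-1 matrices with arbitrary row and column sums, and for the probability that a random graph with degrees $D$ contains a given small subgraph. We also approximate the number of non-negative integer matrices with arbitrary row and column sums and total sum $N$ in deterministic time $\exp\{\ln^{O(1)}(N/\epsilon)\}$.

## 1. Introduction and main results

**(1.1) Graphs with prescribed degrees.** For a vector $D=(d_1,\dots,d_n)$ of non-negative integers, we write $G(D)$ for the set of simple graphs on $V=\{1,\dots,n\}$ in which each vertex $v$ has degree $d_v$.

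Barvinok and Hartigan [BH13] found a formula for $|G(D)|$ that can be evaluated in polynomial time and has relative error $o(1)$. It requires $D$ to be *tame*: the entries of the maximum entropy matrix of $D$ must stay away from 0 and 1. This rules out sparse sequences and sequences with degrees of different orders of magnitude. It also rules out sequences near the boundary of the Erdős–Gallai conditions, where $|G(D)|$ can be very sensitive to small changes of $D$ [JSM92]. The other known formulas have hypotheses of their own, see Section 2.2.

We show that an accurate deterministic estimate is available for every $D$, at the price of quasi-polynomial time. Throughout, $n\ge 2$, and $1/\epsilon\geq 2$ is an integer. An *$\epsilon$-approximation* of a number $Z$ is an integer between $(1-\epsilon)Z$ and $Z$. The letter $\gamma$ denotes an absolute constant.

**(1.2) Theorem.** *There is a deterministic algorithm which, given any $D=(d_1,\dots,d_n)$ and $\epsilon$, computes an $\epsilon$-approximation of $|G(D)|$ in time*
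$$\exp\bigl\{O\bigl(\ln^{\gamma}(n/\epsilon)\bigr)\bigr\}.$$

**(1.3) Matrices with 0-1 entries.** Let $M(R,C)$ be the number of 0-1 matrices with row sums $R=(r_1,\dots,r_a)$ and column sums $C=(c_1,\dots,c_b)$. It is zero unless $\sum r_i=\sum c_j$, in which case
$$M(R,C)=|G(D)|\quad\text{for}\quad D=(r_1+a-1,\dots,r_a+a-1,\ c_1,\dots,c_b).\tag{1.3.1}$$
To see this, note that the sum of the first $a$ degrees exceeds the sum of the last $b$ by $a(a-1)$. This forces the first $a$ vertices to form a clique and the last $b$ to form an independent set. So Theorem 1.2 covers $M(R,C)$ for all margins.

**(1.4) Subgraphs of a random graph.** For a graph $F$ on a set $S\subset V$, let $G(D,F)$ be the set of graphs in $G(D)$ that induce $F$ on $S$.

**(1.5) Theorem.** *An $\epsilon$-approximation of $|G(D,F)|$ can be computed deterministically, for all $D$ and $F$, in time*
$$\exp\bigl\{O\bigl((|S|+\ln(n/\epsilon))^{\gamma}\bigr)\bigr\}.$$

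Theorem 1.2 is the case $S=\emptyset$. Summing over $F$ and dividing by $|G(D)|$, we can approximate the probability of any event that concerns a polylogarithmic number of vertices of a uniformly random graph in $G(D)$. The error is relative, however small the probability is.

**(1.6) Contingency tables.** Let $R=(r_1,\dots,r_m)$ and $C=(c_1,\dots,c_n)$ be positive integer vectors with a common sum $N\ge2$. Let $T(R,C)$ be the number of non-negative integer matrices with these row and column sums.

**(1.7) Theorem.** *An $\epsilon$-approximation of $T(R,C)$ can be computed deterministically, for all $R$ and $C$, in time*
$$\exp\bigl\{O\bigl(\ln^{\gamma}(N/\epsilon)\bigr)\bigr\}.$$

The proofs rest on three observations.

First, consider a few rows of a 0-1 matrix whose sums are close to each other. If these rows are likely to differ in many places, then $\ln M(R,C)$ is, up to a tiny error, a symmetric analytic function of their sums. Hence only the first few power sums of these numbers matter.

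Second, by the pigeonhole principle we can modify the margins, keeping such power sums fixed, until only polylogarithmically many distinct values remain. This compresses the margins into a short *sketch*.

Third, for every $D$ the complete graph can be cut into blocks in which, with high probability, the required randomness is guaranteed by a simple condition on the margins. We do not need to find this decomposition. Every decomposition gives a lower bound for $|G(D)|$, and dynamic programming over sketches does at least as well as the best one.

Section 2 contains an example and discusses earlier work. Section 3 introduces sketches and outlines the argument. The proofs occupy Sections 4–8.

## 2. An example and related work

**(2.1) Equal power sums.** The sets $\{0,4,7,11\}$ and $\{1,2,9,10\}$ have the same sums of first, second and third powers. Suppose that four rows with sums $r,\ r+4,\ r+7,\ r+11$ are given the sums $r+1,\ r+2,\ r+9,\ r+10$ instead. In a random-like matrix with $r$ large, this has almost no effect on the count.

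For general margins the effect can be drastic. The first four rows may be forced to be nested, and then the new margins may admit no matrix at all. Any use of such replacements therefore needs a certificate of randomness. Definition 3.1 supplies one.

**(2.2) Asymptotic formulas.** Besides tame sequences [BH13], formulas for $|G(D)|$ are known for nearly regular sequences [MW90], [LW24], for sparse sequences [MW91], and for some heavy-tailed ones [GW16]. Isaev and McKay [IM25] obtain any polynomial accuracy when the average degree and its complement are at least a power of $n$ and the parameters of the maximum entropy model lie in a bounded range. For contingency tables, see [BH12].

For arbitrary margins, entropy and capacity bounds [Ba09], [Ba10], [BLP23] can be computed deterministically. Their guaranteed approximation factors are in general exponential or worse.

**(2.3) Algorithms.** Randomized polynomial time approximation of $M(R,C)$ is due to Jerrum, Sinclair and Vigoda [JSV04], see also [BBV07]. For $|G(D)|$ it follows, by Tutte's reduction, from the recent randomized algorithm for perfect matchings in general graphs [O26a]. Rapid mixing of the switch chain for all margins and all degree sequences was established in [FQW26] and [O26b].

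The reduction of $M(R,C)$ to a permanent does not give a deterministic algorithm with small relative error. The recent deterministic algorithms for the permanent of an $n\times n$ matrix achieve factors $(1+\epsilon)^n$ [DJ26] and $e^{o(n)}$ [KLM26].

Exact dynamic programming takes polynomial time when the column sums are bounded [MH13]. Contingency tables with a bounded number of rows admit a deterministic approximation scheme [G+11], and tables with "smooth" margins admit a randomized quasi-polynomial one [BLSY10]. We know of no earlier deterministic quasi-polynomial algorithm that approximates $|G(D)|$, $M(R,C)$ or $T(R,C)$ within a constant factor on all inputs.

**(2.4) Sources of the methods.** Section 4 uses the saddle point method, as in [MW90] and [BH13], but in polylogarithmic dimension. Compression by matching moments is known for sums of independent indicators [DP15], [DKS16]. The pigeonhole argument of Section 3.2 is that of Eisenbrand and Shmonin [ES06]. Section 5 uses standard switchings. Cutting a symmetric difference into alternating trails by random pairings is familiar from the study of the switch chain, see [KTV99]. DeSalvo and Zhao [DZ20] decompose a contingency table into its binary digits for the purpose of sampling.

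**(2.5) Limitations.** Our algorithms are quasi-polynomial, and we do not obtain polynomial time. We have not optimized $\gamma$, and the value given by the proof is very large. Theorem 1.7 is quasi-polynomial in $N$, that is, for margins written in unary.

## 3. Sketches of margins

Let us fix an integer $n\ge2$ and a number $0<\delta\le1/2$, and put
$$K=\lceil\gamma_0\ln(n/\delta)\rceil,\qquad k=K^4,$$
where $\gamma_0$ is a sufficiently large absolute constant.

By *margins* we mean integer vectors $R=(r_1,\dots,r_a)$ and $C=(c_1,\dots,c_b)$ with $a,b\le n$, $0\le r_i\le b$ and $0\le c_j\le a$. The number $M(R,C)$ does not depend on the order of the entries of $R$ or $C$.

**(3.1) Definition.** The margins $(R,C)$ are *admissible* if at least one of the following conditions holds:

- (a) $a<k$;
- (b) $\max r_i\le k^{16}$;
- (c) $\max r_i\le 1.01\min r_i$ and $\max c_j\le 0.6\,a$.

To produce admissible margins, we will group rows according to the following *ranges*. Let $z_s=\frac12k^{16}(1.001)^{s-1}$, and let $s^*\geq1$ be the least index with $z_{s^*}>n+k$. Put
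$$\Omega_0=(-\infty,z_1),\qquad \Omega_s=[z_s,z_{s+1})\ \ \text{for } 1\le s<s^*,\qquad \Omega_{s^*}=[z_{s^*},\infty).$$
There are $O(\ln n)$ ranges.

**(3.2) Moves and sketches.** Let $\kappa=k$ or $\kappa=k^{17}$. A *window* is an interval
$$\bigl(z,\ (1+\kappa^{-8})z\bigr],\quad\text{where } z=\kappa^{16}(1+\kappa^{-8})^s \text{ for an integer } s\ge0.$$
A *$\kappa$-move* on a list of integers takes $\kappa$ entries that lie in one window and replaces them by $\kappa$ numbers, each equal to one of those entries. The sums of $p$-th powers must stay unchanged for $p=1,\dots,K$.

We read a list of at most $n$ integers from $[0,n]$, one entry at a time. We maintain a multiset that has fewer than $\kappa$ distinct values in each window.

Suppose that after an insertion some window contains $\kappa$ distinct values. As $P$ runs over the $2^\kappa$ subsets of these values, the vector $\bigl(\sum_{x\in P}x^p\bigr)_{p=0}^K$ takes at most $(\kappa n^K+1)^{K+1}<2^\kappa$ values. So two different subsets give the same vector. Removing their intersection, we get disjoint non-empty sets $P$ and $P'$ of equal size, with equal power sums up to order $K$. We find the first such pair by exhaustive search.

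Replacing one copy of each element of $P$ by one copy of each element of $P'$ is a $\kappa$-move. We repeat it until some element of $P$ disappears from the multiset. This takes at most $n$ moves.

The *$\kappa$-sketch* of the list consists of the resulting multiset, together with the minimum and the maximum of the numbers read. The multiset is obtained from the list by at most $n^2$ moves. It has at most
$$\kappa^{16}+1+\kappa\,(2\kappa^8\ln n+1)=k^{O(1)}$$
distinct values. Hence there are only $\exp\{k^{O(1)}\}$ possible sketches, and a sketch can be updated in time $\exp\{k^{O(1)}\}$.

We always use $k$-sketches for row sums and $k^{17}$-sketches for column sums. The two sketches determine whether the original margins are admissible.

**(3.3) Theorem.** *Let $(R,C)$ be admissible, and let $R'$ and $C'$ be the multisets in the sketches of $R$ and $C$, read in any order. Then*
$$(1-\delta)M(R,C)\le M(R',C')\le(1-\delta)^{-1}M(R,C).$$

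**(3.4) Weights.** Suppose that a subroutine supplies a $\delta$-approximation $\widehat M$ of $M(R',C')$. We define the *weight* of the pair of sketches by $W=\lceil(1-\delta)\widehat M\rceil$ if the margins are admissible, and by $W=0$ otherwise. Theorem 3.3 gives
$$\begin{aligned}&W\le M(R,C)&&\text{for all margins},\\ &W\ge(1-\delta)^3M(R,C)&&\text{for admissible margins}.\end{aligned}\tag{3.4.1}$$

**(3.5) Plan of the proofs.** In Section 4 we show that a move has a negligible effect on matrices with only $\kappa$ rows and many non-constant columns. In Section 5 we show that admissibility provides these columns, and we deduce Theorem 3.3.

In Section 6 we prove that every degree sequence has a hierarchical decomposition into blocks whose margins are admissible with high probability. Section 7 turns this into a recursive algorithm. In Section 8 we treat the binary digits of a contingency table as 0-1 matrices.

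All constants implied by the $O$ notation are absolute. A *line* of a matrix is a row or a column.

## 4. Matrices with few rows

Here we establish the analytic fact behind the moves.

**(4.1) Theorem.** *Let $\kappa$ exceed a sufficiently large absolute constant, and let $m\ge\kappa^{15}$. Let $C=(c_1,\dots,c_m)$ be an integer vector with $1\le c_j\le\kappa-1$. Suppose that $R,R'\in\mathbb Z^\kappa$ satisfy $\sum r_i=\sum c_j$ and*
$$\sum_i r_i^p=\sum_i (r_i')^p\quad\text{for } p=1,\dots,K,$$
*and that all entries of $R$ and $R'$ lie in an interval of length $m\kappa^{-7}$. Then $M(R,C)$ and $M(R',C)$ are positive and*
$$|\ln M(R,C)-\ln M(R',C)|\le 2^{1-K}m+O(e^{-\kappa}).$$

*Proof.* Let $H\subset\mathbb R^\kappa$ be the hyperplane of vectors with zero sum, and let $H_{\mathbb C}$ be its complexification. We write $s\cdot t=\sum s_it_i$, and $\|t\|$ for the Hermitian norm.

Let $\xi_1,\dots,\xi_m\in H$ be independent, where $\xi_j$ is a uniformly random 0-1 vector with $c_j$ ones, minus its expectation. Put $\xi=\sum\xi_j$. If $z$ is the orthogonal projection of $R$ onto $H$, then
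$$M(R,C)=\mathbf P\{\xi=z\}\prod_j\binom{\kappa}{c_j}.\tag{4.1.1}$$

*Step 1: the saddle point.* Since $\|\xi_j\|\le\sqrt\kappa$, the function
$$\Lambda(t)=\sum_j\ln\mathbf E\,e^{t\cdot\xi_j},\qquad t\in H_{\mathbb C},$$
is analytic and bounded by $m$ for $\|t\|\le1/(4\sqrt\kappa)$. It vanishes at $0$ together with its gradient. Its Hessian at $0$ is $\sigma I$, where
$$\sigma=\sum_j\frac{c_j(\kappa-c_j)}{\kappa(\kappa-1)},\qquad \frac m\kappa\le\sigma\le m.$$
By Cauchy's estimates, $\|\Lambda''(t)-\sigma I\|=O(m\kappa^{3/2}\|t\|)$ for $\|t\|\le 1/(8\sqrt\kappa)$. With $\rho=\kappa^{-5}$, it follows that
$$\|\Lambda''(t)-\sigma I\|\le\sigma\kappa^{-2}\quad\text{for } \|t\|\le3\rho.\tag{4.1.2}$$

Now let $z\in H_{\mathbb C}$ be any vector with $\|z\|\le\sigma\rho$. By (4.1.2), the map $t\mapsto t+(z-\nabla\Lambda(t))/\sigma$ is a contraction of the ball $\|t\|\le2\rho$. Its fixed point $t=t(z)$ satisfies $\nabla\Lambda(t)=z$. The map $z\mapsto t(z)$ is analytic, takes real vectors to real vectors, and commutes with permutations of the coordinates.

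*Step 2: a symmetric analytic function.* With $t=t(z)$, put
$$Y(z)=\int_{\phi\in H,\ \|\phi\|\le\rho}\exp\bigl\{\Lambda(t+i\phi)-\Lambda(t)-iz\cdot\phi\bigr\}\,d\phi,\qquad Y_0=\Bigl(\frac{2\pi}{\sigma}\Bigr)^{(\kappa-1)/2}.$$
By (4.1.2), the exponent differs from $-\sigma\|\phi\|^2/2$ by at most $\kappa^{-2}\sigma\|\phi\|^2/2$. Comparing with the Gaussian integral over $H$ and using $\sigma\rho^2\ge\kappa^4$, we obtain
$$\Bigl|\frac{Y(z)}{Y_0}-1\Bigr|\le(1-\kappa^{-2})^{-\kappa/2}-1+2^{\kappa/2}e^{-\sigma\rho^2/4}\le\frac12.\tag{4.1.3}$$
Therefore
$$\Phi(z)=\Lambda(t)-z\cdot t+\ln\bigl(Y(z)/Y_0\bigr)$$
is a symmetric analytic function on the ball $\|z\|\le\sigma\rho$. There it satisfies $|\Phi|\le6\sigma\rho^2+1\le m$.

*Step 3: Fourier inversion.* Let $z$ again be the projection of $R$. Then $\|z\|\le m\kappa^{-6.5}\le\sigma\rho/2$, and $t=t(z)$ is real. Let $\mathbf E_t$ denote expectation after the law of each $\xi_j$ is reweighted by $e^{t\cdot\xi_j}$. Since $\xi-z$ is an integer vector in $H$,
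$$\mathbf P\{\xi=z\}=\frac{e^{\Lambda(t)-z\cdot t}}{\operatorname{vol}\Pi}\int_\Pi\mathbf E_t\,e^{i\phi\cdot(\xi-z)}\,d\phi,$$
where
$$\Pi=\{\phi\in H:\ |\phi_l-\phi_\kappa|\le\pi\text{ for all } l\},\qquad \operatorname{vol}\Pi\le(2\pi)^\kappa.$$
The ball $\|\phi\|\le\rho$ lies in $\Pi$ and contributes $Y(z)$ to the integral.

Outside the ball, $\psi=|\phi_l-\phi_\kappa|\ge\rho/\sqrt\kappa$ for some $l$. The 0-1 vectors with $c_j$ ones whose $l$-th and $\kappa$-th coordinates differ form at least a fraction $2/\kappa$ of all such vectors. Pairing them by exchanging these two coordinates gives
$$|\mathbf E\,e^{i\phi\cdot\xi_j}|\le1-\frac2\kappa\Bigl(1-\cos\frac\psi2\Bigr)\le1-\frac{\psi^2}{5\kappa}.$$
The reweighted law of $\xi_j$ gives each point at least half of its original probability. Hence $|\mathbf E_te^{i\phi\cdot\xi_j}|\le1-\kappa^{-12}/10$. So the integral outside the ball is at most
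$$(2\pi)^\kappa\exp\{-m\kappa^{-12}/10\}\le e^{-\kappa}m^{-\kappa/2}\le e^{-\kappa}Y_0,$$
where we used $m\ge\kappa^{15}$. Together with (4.1.1) and (4.1.3), this yields
$$\ln M(R,C)=\text{const}+\Phi(z)+O(e^{-\kappa}),$$
with a constant that depends only on $\kappa$ and $C$. The same formula holds for $R'$.

*Step 4: Taylor expansion.* Write $\Phi=\sum_p\Phi_p$, where $\Phi_p$ is a homogeneous symmetric polynomial of degree $p$. For $\|z\|\le\sigma\rho/2$, Cauchy's estimate gives $|\Phi_p(z)|\le2^{-p}m$.

As a function of $R$, the value $\Phi_p(z)$ is a symmetric polynomial of degree at most $p$. It is therefore determined by the first $p$ power sums of $R$. So the terms with $p\le K$ are the same for $R$ and $R'$, and the remaining terms differ by at most $2^{1-K}m$ in total. ∎

## 5. Two lines of a random matrix

To apply Theorem 4.1, we need to know that parallel lines of a random matrix are far from identical.

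**(5.1) Lemma.** *Suppose that $(R,C)$ satisfies condition (c) of Definition 3.1. Fix two parallel lines, the first of which has sum $s\ge k^{16}$. Then these lines differ in at most $s/250$ positions in at most $e^{-k}M(R,C)$ of the matrices with margins $(R,C)$.*

*Proof.* Let $M_j$ be the number of matrices in which the two lines differ in exactly $j$ positions. We show that
$$M_j\le M_{j+2}/2\quad\text{for } j\le s/110.\tag{5.1.1}$$
Iterating gives $M_j\le2^{-s/400}M(R,C)$ for $j\le s/250$. The lemma follows, since $(n+1)2^{-s/400}\le e^{-k}$.

Put $w=\min r_i$. We may assume that a matrix with these margins exists, so that $w>0$. In a matrix counted by $M_j$, let $A$ be the set of positions where both lines have 1, and let $B$ be the set where both have 0. A *switch* exchanges zeros and ones in a $2\times2$ submatrix whose row and column sums are all 1. It preserves the margins.

*Two rows.* Let $v$ be the first row. Here $j\le0.01w$ and $0.99w\le|A|\le1.01w$. Choose a row $u$ and columns $x\in A$, $y\in B$ such that $u$ has 0 in column $x$ and 1 in column $y$. The switch on rows $v,u$ and columns $x,y$ increases $j$ by 2.

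If row $u$ has $g_u$ zeros in $A$, then it has at least
$$w-(|A|-g_u)-j\ge g_u-0.02w$$
ones in $B$. Every column has at least $0.4a$ zeros, so the average of $g_u$ over all rows is at least $0.4|A|\geq 0.39w$. By convexity, the number of switches is at least
$$\sum_ug_u(g_u-0.02w)\ge0.14\,aw^2.$$
Each matrix counted by $M_{j+2}$ arises from at most $(j+2)^2a\le(s/100)^2a$ switches. Since $s\le1.01w$, inequality (5.1.1) follows.

*Two columns.* Let $x$ be the first column. Since $s\le0.6a$, we have
$$|A|\ge0.99s,\qquad |B|\ge0.39a\geq0.39s,\qquad |A|+|B|\ge0.99a.$$
Choose rows $v\in A$, $u\in B$ and a column $y$ in which $v$ has 0 and $u$ has 1. The switch on rows $v,u$ and columns $x,y$ increases $j$ by 2.

Let $g_y$ and $f_y$ be the proportions of ones of column $y$ in $A$ and in $B$ respectively. As $c_y\le0.6a$, we have $\min\{f_y,g_y\}\le0.61$, and hence $f_yg_y\le0.38(f_y+g_y)$. Both $\sum f_y$ and $\sum g_y$ lie between $w$ and $1.01w$. So the number of switches is
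$$|A||B|\sum_yf_y(1-g_y)\ge|A||B|\,(w-0.38\cdot2.02w)\ge0.08\,s^2w.$$
Each matrix counted by $M_{j+2}$ arises from at most $1.01w(j+2)^2\le1.01w(s/100)^2$ switches. This proves (5.1.1). ∎

**(5.2) Proof of Theorem 3.3.** We pass from $(R,C)$ to $(R',C')$ by at most $2n^2$ moves. Moves create no new values, so all intermediate margins satisfy the same condition of Definition 3.1 as $(R,C)$.

Consider one $\kappa$-move. It acts on a set $U$ of $\kappa$ parallel lines whose sums lie in a window $(z,(1+\kappa^{-8})z]$, where $z\ge\kappa^{16}$. Call a perpendicular line *mixed* if it has both a 0 and a 1 in $U$. Call a matrix *good* if it has at least $z/250$ mixed lines.

We claim that, both before and after the move, all but a fraction $e^{-k}$ of the matrices are good.

- Under (a), no moves occur. There are fewer than $k$ rows, and all column sums are less than $k$.
- Under (b), no row moves occur. In a column move, $U$ consists of $k^{17}$ columns, and no row has that many ones. So every row that has a 1 in $U$ is mixed, and all matrices are good.
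- Under (c), the claim follows from Lemma 5.1 applied to two lines of $U$.

Now fix all entries outside $U$. This determines the sums of the perpendicular lines inside $U$, and hence whether the matrix is good. Suppose that it is good, with $m\le n$ mixed lines.

Delete the perpendicular lines that are not mixed. This subtracts the same integer from the sums of all lines of $U$, both before and after the move, so the equality of power sums is preserved. Since $m\ge z/250$, we have $m\ge\kappa^{15}$ and $z\kappa^{-8}\le m\kappa^{-7}$. By Theorem 4.1, transposed if necessary, the move changes the number of ways to fill $U$ by a factor
$$\exp\{O(n2^{-K}+e^{-k})\}.$$

Summing over the entries outside $U$ and using the claim, we see that the move changes $M$ by a factor of the same form. All moves together change it by a factor $\exp\{O(n^32^{-K}+n^2e^{-k})\}$. This proves the theorem if $\gamma_0$ is large enough. ∎

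## 6. Cutting a random graph into blocks

Let $D$, $S$ and $F$ be as in Theorem 1.5, with $n\ge20$ and $S\neq V$. We relabel the vertices so that $V\setminus S=\{1,\dots,n'\}$ and $d_1\ge\dots\ge d_{n'}$.

**(6.1) Blocks and plans.** A subset of $V\setminus S$ is *simple* if it is a union of at most two intervals.

A *block* is a product $A\times B$ of disjoint non-empty simple sets with $|A|+|B|\le0.8n$, together with a sign. A graph defines a 0-1 matrix in each block, with rows indexed by $A$ and columns by $B$. The ones mark edges if the sign is $+$, and non-edges if the sign is $-$.

A *split* of a simple set $X$ with $|X|\ge2$ consists of two things:

- a partition of $X$ into simple sets $I$ and $J$ with $|I|=\lfloor|X|/2\rfloor$;
- a partition of $I\times J$ into at most $k$ blocks.

A *plan* is obtained by splitting $V\setminus S$, then splitting its two parts, and so on down to single vertices. Every pair of vertices outside $S$ lies in exactly one block of a plan.

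We prove that a suitable plan always exists.

**(6.2) Theorem.** *If $G(D,F)\ne\emptyset$, there is a plan with the following property. For all but a fraction $\delta$ of the graphs in $G(D,F)$, the matrices in all blocks have admissible margins.*

Let $G$ be uniform in $G(D,F)$, and let $p_{uv}$ be the probability that $uv$ is an edge of $G$. We need two lemmas.

**(6.3) Lemma.** *If $u,v,x\notin S$ are distinct and $d_u\ge d_v$, then $p_{ux}\ge p_{vx}$.*

*Proof.* Let $\Delta$ be the set of vertices other than $u,v$ that are adjacent to exactly one of them. Condition on $\Delta$ and on all pairs other than those joining $\{u,v\}$ to $\Delta$. The neighbors of $u$ in $\Delta$ then form a uniformly random subset of a fixed size, which is at least $|\Delta|/2$. The rest of $\Delta$ is adjacent to $v$. ∎

**(6.4) Lemma.** *There is an absolute constant $\gamma_1$ such that the following holds. Let $v\notin S$ and $B\subset V\setminus\{v\}$. Let $Z$ be the number of neighbors, or the number of non-neighbors, of $v$ in $B$. Then*
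$$\mathbf P\bigl\{|Z-\mathbf EZ|>0.001\,\mathbf EZ+s\bigr\}\le e^{-s/\gamma_1}\quad\text{for } s\ge\gamma_1\ln n.$$

*Proof.* By passing to complementary graphs, we may assume that $Z$ counts neighbors. Let $G'$ be an independent copy of $G$, and let $Z'$ be the corresponding count.

Color the edges of $G\setminus G'$ red and those of $G'\setminus G$ blue. At every vertex there are equally many red and blue edges. At each vertex other than $v$, match the red edges to the blue ones by a uniformly random bijection. Following these pairings cuts the symmetric difference $G\triangle G'$ into alternating trails. Each trail either is closed and avoids $v$, or meets $v$ exactly in its first and last edges.

Condition on $G\cap G'$, on $G\triangle G'$ and on the pairings, but forget the colors. The number of possible pairings depends only on $G\triangle G'$. So the conditional law is uniform on the colorings that alternate along every trail and have equally many red and blue edges at $v$.

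Each trail has two alternating colorings, which we encode by a sign $\varepsilon_l=\pm1$. The balance at $v$ constrains only the trails whose two end edges have the same color. There are $2h\le n$ such trails, and exactly $h$ of them must have red ends. Thus the conditional law is that of independent uniform signs, conditioned on an event of probability
$$\binom{2h}{h}4^{-h}\ge\frac1{n+1}.$$

The sum $Z+Z'$ is fixed by the conditioning. Moreover, $Z-Z'=\sum\varepsilon_la_l$, where $|a_l|\le2$ and $\sum|a_l|\le Z+Z'$. By Hoeffding's inequality, for $\lambda\ge4\ln n$,
$$\mathbf P\bigl\{|Z-Z'|>2\sqrt{\lambda(Z+Z')}\bigr\}\le2(n+1)e^{-\lambda}\le e^{-\lambda/2}.$$
Outside this event, $|\sqrt Z-\sqrt{Z'}|\le2\sqrt\lambda$. Averaging over $Z'$, we find a number $z$ such that, with probability at least $1-e^{-\lambda/2}$,
$$|Z-z|\le4\sqrt{\lambda z}+4\lambda\le10^{-4}z+O(\lambda).$$
Since $ne^{-\lambda/2}\le1$, we also have $|\mathbf EZ-z|\le10^{-4}z+O(\lambda)$. Combining the two bounds proves the lemma. ∎

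**(6.5) Proof of Theorem 6.2.** We first put the vertices outside $S$ in a new order and give each of them a sign.

Suppose that the vertices not yet listed form an interval $[u,v]$ with $u<v$. If $p_{uv}\le1/2$, we list $v$ next, with sign $+$. Otherwise we list $u$ next, with sign $-$. The last vertex gets sign $+$. By Lemma 6.3, for every vertex $x$ and every vertex $y$ listed after it,
$$p_{xy}\le\tfrac12\ \text{ if $x$ has sign } +,\qquad 1-p_{xy}\le\tfrac12\ \text{ if $x$ has sign } -.\tag{6.5.1}$$
In any set of consecutively listed vertices, those of each sign form an interval. Such a set is therefore simple.

We split a set $X$ of consecutively listed vertices into its first half $I$ and its second half $J$. We cut $J$ once more into two consecutive halves. For each non-empty half $B$ of $J$, each sign, and each range $\Omega_s$, let $A$ be the set of vertices $x\in I$ of that sign for which the following number lies in $\Omega_s$:
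$$\sum_{y\in B}p_{xy}\ \text{ for the sign } +,\qquad \sum_{y\in B}(1-p_{xy})\ \text{ for the sign } -.$$
By Lemma 6.3, $A$ is an interval. The non-empty products $A\times B$, with their signs, partition $I\times J$. There are $O(\ln n)\le k$ of them, and $|A|+|B|\le3n/4+1\le0.8n$. So we have defined a plan.

Apply Lemma 6.4 with $s=k/20$ to every line of every block. There are at most $n^2$ such lines. Hence, with probability at least $1-n^2e^{-k/(20\gamma_1)}\ge1-\delta$, each line sum differs from its expectation $\mu$ by at most $0.001\mu+k/20$. Assume this event, and consider a block with $a$ rows.

If $a<k$, condition (a) holds. If the block corresponds to the range $\Omega_0$, condition (b) holds.

Otherwise, all its row sums lie in $[0.998z_s,\,1.003z_s]$ for one value of $s$. By (6.5.1), all its column sums are at most $0.5005a+k/20\le0.6a$. So condition (c) holds. ∎

## 7. Proof of Theorems 1.2 and 1.5

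If $n<20$ or $S=V$, we count directly. Otherwise we put $\delta=\epsilon/(2n^2)$ and define $K$ and $k$ as in Section 3.

Blocks have at most $0.8n$ lines. So, by (1.3.1), the weights of Section 3.4 can be computed by recursive calls of the algorithm with at most $0.8n$ vertices, with $S=\emptyset$, and with error $\delta$. By induction on $n$, we may use (3.4.1).

**(7.1) The algorithm.** A *run* constructs a plan and traverses it depth first, starting at $V\setminus S$. It consists of steps of three kinds.

- **Open.** On reaching a set $X$ with $|X|\ge2$, select a split of $X$, and start empty row and column sketches for each of its blocks. The run then treats $I$, then treats $J$, and then closes $X$.
- **Visit.** On reaching a single vertex $v$, all blocks that contain $v$ belong to open sets. Select the sum of the line of $v$ in each of these blocks, and select the neighbors of $v$ in $S$. The selection must give $v$ total degree $d_v$, where a line sum in a block of sign $-$ counts non-neighbors. Insert the line sums into the sketches.
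- **Close.** On closing $X$, the sketches of its blocks are complete. Discard them.

The *state* of a partial run consists of the open sets and their splits, the sketches of their blocks, the current degrees of the vertices of $S$ (counting the edges of $F$), and the position of the next step. We define the *value* of a state backwards.

- At the end of the run, the value is 1 if all vertices of $S$ have their prescribed degrees, and 0 otherwise.
- Before an Open step, it is the maximum, over all splits, of the value of the next state. If there is no split, it is 0.
- Before a Visit step, it is the sum, over all selections, of the value of the next state.
- Before a Close step, it is the value of the next state multiplied by the weights of the blocks of $X$.

The algorithm computes the values of all reachable states and returns the value $Z$ of the initial state.

**(7.2) The upper bound.** Consider a partial run, and remember all its selections exactly. Call a pair of vertices *settled* if it lies inside $S$, or joins $S$ to a visited vertex, or lies in a block of a closed set.

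Let $Q$ be the number of ways to decide which unsettled pairs are edges, subject to two requirements:

- every visited vertex has its selected line sums in the blocks of the open sets;
- every other vertex has its prescribed degree, where for vertices of $S$ we include the edges of $F$ and the edges already selected.

Initially $Q=|G(D,F)|$, and at the end of the run $Q$ equals the value of the state. An Open step does not change $Q$, whichever split is selected. Before a Visit step, $Q$ is the sum of its values after all possible selections. Before a Close step, all line sums in the blocks of $X$ have been selected. So $Q$ equals its next value multiplied by the numbers $M(R,C)$ of these blocks.

By the first inequality of (3.4.1) and backward induction, the value of the state never exceeds $Q$. In particular, $Z\le|G(D,F)|$.

**(7.3) The lower bound.** We may assume that $G(D,F)\neq\emptyset$. If we always select the splits of the plan of Theorem 6.2, the value can only decrease. Therefore
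$$Z\ge\sum\ \prod_{\text{blocks}}W,$$
where the sum is over all sequences of Visit selections for that plan which give the vertices of $S$ their prescribed degrees.

The number of graphs that correspond to one such sequence is the product of the numbers $M(R,C)$ over the blocks. There are at most $\binom n2$ blocks. By the second inequality of (3.4.1) and Theorem 6.2,
$$Z\ge(1-\delta)^{3\binom n2+1}|G(D,F)|\ge(1-\epsilon)|G(D,F)|.$$

**(7.4) Complexity.** At most $\log_2n+1$ sets are open at any time. Each has $n^{O(k)}$ possible splits and at most $2k$ sketches. So the number of states and the number of selections at each step are at most $\exp\{(k+|S|)^{O(1)}\}$. By Section 7.2, all values are integers not exceeding $2^{n^2}$.

Each recursive call has $S=\emptyset$, at most $0.8n$ vertices, and error $\epsilon/(2n^2)$. The recursion thus has depth $O(\ln n)$. Throughout it, the logarithm of the inverse error is $O(\ln^2(n/\epsilon))$.

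It follows that each call below the top level performs $\exp\{\ln^{O(1)}(n/\epsilon)\}$ operations and further calls. Multiplying over the $O(\ln n)$ levels gives a bound of the same form. This proves Theorem 1.5, and with it Theorem 1.2. ∎

## 8. Proof of Theorem 1.7

We use the notation of Section 3 with $N$ in place of $n$, and with $\delta=\epsilon/(4N^2)$. The weights of Section 3.4 are now supplied by Theorem 1.2. We may assume that $c_1=\max c_j$.

**(8.1) Layers and colors.** A table $(x_{ij})$ is determined by its columns $2,\dots,n$. The only conditions on these columns are that their sums are $c_2,\dots,c_n$ and that their row sums are at most $r_1,\dots,r_m$.

For $0\le l\le\log_2N$, the $l$-th binary digits of the entries in these columns form a 0-1 matrix, which we call the $l$-th *layer*. Let $r_{il}$ be the sum of row $i$ in this layer.

We group the rows of each layer by a randomly perturbed row sum. Let $\eta_{il}$ be independent random integers with
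$$\mathbf P\{\eta_{il}=u\}=\tfrac1{19}(0.9)^{|u|}\quad\text{for } u\in\mathbb Z.$$
Row $i$ gets *color* $s$ in layer $l$ if $r_{il}+\eta_{il}\in\Omega_s$. Given $r_{il}=r$, this happens with an explicit rational probability $\pi_s(r)$, and
$$\pi_s(r+1)\le\pi_s(r)/0.9.\tag{8.1.1}$$
The rows of color $s$ in layer $l$ form a 0-1 matrix, which we call the *block* $(l,s)$. There are $O(\ln^2N)$ blocks.

**(8.2) Lemma.** *For a uniformly random table and independent perturbations $\eta_{il}$, all blocks have admissible margins with probability at least $1-\delta$.*

*Proof.* With probability $1-O(N^2\,0.9^k)$, all $|\eta_{il}|$ are at most $k$. In that case the blocks of color 0 satisfy condition (b). In every other block, the row sums are within a factor $1.01$ of each other. It remains to bound the column sums in blocks with at least $k$ rows.

Fix $j\ge2$ and a block $(l,s)$. Condition on all columns of the table except the first and the $j$-th. This fixes the numbers $t_i=x_{i1}+x_{ij}$. The vector $(x_{ij})_i$ is then uniform among the integer vectors with $0\le x_{ij}\le t_i$ and sum $c_j$.

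Let $A_u$ be the coefficient of $y^u$ in $\prod_i(1+y+\dots+y^{t_i})$. The sequence $A_u$ is log-concave and symmetric about $(c_1+c_j)/2\ge c_j$. Hence $\tau=A_{c_j-1}/A_{c_j}$ lies in $(0,1]$, and $A_u\tau^u$ is largest at $u=c_j$.

Consider independent random variables $x_i\in\{0,\dots,t_i\}$ with $\mathbf P\{x_i=x\}$ proportional to $\tau^x$. The law of column $j$ is the law of $(x_i)$ conditioned on $\sum x_i=c_j$. By the choice of $\tau$, this event has probability at least $1/(N+1)$.

We now work with the independent variables. The $l$-th digit of $x_i$ equals 1 with probability at most $1/2$. Indeed, $x\mapsto x-2^l$ maps the values with digit 1 injectively to values with digit 0, and it does not decrease the probability.

The color of row $i$ in layer $l$ depends only on this digit and on $\eta_{il}$. So, given the colors in layer $l$, the digits are still independent. By (8.1.1), each of them equals 1 with conditional probability at most $1/1.9<0.53$.

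By Hoeffding's inequality, the probability that block $(l,s)$ has $a\ge k$ rows and more than $0.6a$ ones in column $j$ is at most $e^{-k/200}$. For the original law, the bound becomes $(N+1)e^{-k/200}$. Summing over $j$, $l$ and $s$ proves the lemma. ∎

**(8.3) The algorithm.** We make the following selections, first for the rows and then for the columns.

- Row $i$ selects, in each layer $l$, a sum $r_{il}\in\{0,\dots,n-1\}$ and a color $s_{il}$, subject to $\sum_l2^lr_{il}\le r_i$.
- Column $j\ge2$ selects its sum $c_{jls}$ in each block $(l,s)$, between 0 and the number of rows of that block, subject to $\sum_{l,s}2^lc_{jls}=c_j$.

Since $\sum_s\pi_s(r)=1$ for every $r$, we have the exact identity
$$T(R,C)=\sum_{\text{selections}}\ \prod_{i,l}\pi_{s_{il}}(r_{il})\prod_{\text{blocks}}M(\text{margins of the block}).\tag{8.3.1}$$

Let $Z$ be the sum (8.3.1) with each factor $M$ replaced by the corresponding weight $W$. Blocks without rows have $W=M=1$, and there are at most $N^2$ other blocks. By (3.4.1) and Lemma 8.2,
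$$T(R,C)\ge Z\ge(1-\delta)^{3N^2+1}T(R,C)\ge(1-\epsilon)T(R,C).$$

The number $Z$ can be computed exactly by dynamic programming. We process one line at a time, and take as the state the sketches of all $O(\ln^2N)$ blocks. There are $\exp\{k^{O(1)}\}$ states and $\exp\{k^{O(1)}\}$ selections for each line. The rational numbers involved have bit length polynomial in $kN$. By Theorem 1.2, each weight is computed in time $\exp\{\ln^{O(1)}(N/\epsilon)\}$. The algorithm returns $\lceil Z\rceil$. ∎

## References

[Ba09] A. Barvinok, Asymptotic estimates for the number of contingency tables, integer flows, and volumes of transportation polytopes, *Int. Math. Res. Not.* (2009), 348–385.

[Ba10] A. Barvinok, On the number of matrices and a random matrix with prescribed row and column sums and 0-1 entries, *Adv. Math.* 224 (2010), 316–339.

[BH12] A. Barvinok and J. A. Hartigan, An asymptotic formula for the number of non-negative integer matrices with prescribed row and column sums, *Trans. Amer. Math. Soc.* 364 (2012), 4323–4368.

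[BH13] A. Barvinok and J. A. Hartigan, The number of graphs and a random graph with a given degree sequence, *Random Structures Algorithms* 42 (2013), 301–348.

[BLSY10] A. Barvinok, Z. Luria, A. Samorodnitsky and A. Yong, An approximation algorithm for counting contingency tables, *Random Structures Algorithms* 37 (2010), 25–66.

[BBV07] I. Bezáková, N. Bhatnagar and E. Vigoda, Sampling binary contingency tables with a greedy start, *Random Structures Algorithms* 30 (2007), 168–205.

[BLP23] P. Brändén, J. Leake and I. Pak, Lower bounds for contingency tables via Lorentzian polynomials, *Israel J. Math.* 253 (2023), 43–90.

[DP15] C. Daskalakis and C. Papadimitriou, Sparse covers for sums of indicators, *Probab. Theory Related Fields* 162 (2015), 679–705.

[DZ20] S. DeSalvo and J. Zhao, Random sampling of contingency tables via probabilistic divide-and-conquer, *Comput. Statist.* 35 (2020), 837–869.

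[DKS16] I. Diakonikolas, D. M. Kane and A. Stewart, Properly learning Poisson binomial distributions in almost polynomial time, *Proc. COLT* (2016).

[DJ26] D. Dong and V. Jain, A deterministic $(1+\varepsilon)^n$ approximation for the permanent of a nonnegative matrix, arXiv:2609.11049.

[ES06] F. Eisenbrand and G. Shmonin, Carathéodory bounds for integer cones, *Oper. Res. Lett.* 34 (2006), 564–568.

[FQW26] W. Fu, Q. Qin and G. Wang, Spectral gap for the binary fixed-margin swap chain, arXiv:2606.22636.

[GW16] P. Gao and N. Wormald, Enumeration of graphs with a heavy-tailed degree sequence, *Adv. Math.* 287 (2016), 412–450.

[G+11] P. Gopalan, A. Klivans, R. Meka, D. Štefankovič, S. Vempala and E. Vigoda, An FPTAS for #Knapsack and related counting problems, *Proc. FOCS* (2011).

[IM25] M. Isaev and B. D. McKay, Asymptotic enumeration of graph factors by cumulant expansion, arXiv:2508.18731.

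[JSM92] M. Jerrum, A. Sinclair and B. D. McKay, When is a graphical sequence stable?, in *Random Graphs, Vol. 2*, Wiley, 1992.

[JSV04] M. Jerrum, A. Sinclair and E. Vigoda, A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries, *J. ACM* 51 (2004), 671–697.

[KTV99] R. Kannan, P. Tetali and S. Vempala, Simple Markov-chain algorithms for generating bipartite graphs and tournaments, *Random Structures Algorithms* 14 (1999), 293–308.

[KLM26] S. Kudria, J. Luo and M. Majid, Subexponential approximation of the permanent in deterministic polynomial time, arXiv:2609.10516.

[LW24] A. Liebenau and N. Wormald, Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, *J. Eur. Math. Soc.* 26 (2024), 1–40.

[MW90] B. D. McKay and N. C. Wormald, Asymptotic enumeration by degree sequence of graphs of high degree, *European J. Combin.* 11 (1990), 565–580.

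[MW91] B. D. McKay and N. C. Wormald, Asymptotic enumeration by degree sequence of graphs with degrees $o(n^{1/2})$, *Combinatorica* 11 (1991), 369–382.

[MH13] J. W. Miller and M. T. Harrison, Exact sampling and counting for fixed-margin matrices, *Ann. Statist.* 41 (2013), 1569–1592.

[O26a] OpenAI, A fully polynomial randomized approximation scheme for perfect matchings in general graphs, preprint, github.com/openai/math, 2026.

[O26b] OpenAI, Polynomial mixing of the switch chain for every graphical degree sequence, preprint, github.com/openai/math, 2026.
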